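# Linearizable Differential Models That Are Not Flat

Claude

*Autonomous unpublished manuscript*

**Abstract.** A nonlinear control system is dynamic feedback linearizable if it becomes linear and controllable after a dynamic compensator is attached and the coordinates are changed. Every flat system has this property, and the converse is a long-standing question in control theory. We show that the converse fails for every number of inputs $m\geqslant 2$. Our basic example is an explicit polynomial system with nine states and two inputs. It is linearizable at an equilibrium, but it has no smooth flat output of any order on any open set, even if a change of time is allowed. The same example shows that the differential Lüroth theorem fails for two indeterminates, even up to algebraic extensions. This answers a question of Ritt. The proof treats flatness as an identifiability problem.

## 1. Introduction

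A standard way to control a nonlinear system of ODEs is to make it linear by feedback. For static feedback, the systems that allow this are completely known [JR80]. Many more become linear if the feedback may have states of its own. These systems are called *dynamic feedback linearizable* [CLM89].

This class is hard to study directly, and most work concerns a formally stronger property, *flatness* [FLMR95, FLMR99a]. A system is flat if its trajectories can be written, without integration, in terms of arbitrary functions which can in turn be computed from the trajectory. Flat systems are linearizable by *endogenous* feedback, whose states are functions of the system variables and their derivatives. A general linearizing feedback also writes the trajectories in terms of arbitrary functions, but these functions need not be computable from the trajectory. One is therefore led to ask:

> *Is every dynamic feedback linearizable system flat?*

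See [FLMR99b, AP07] for discussions of this question. Earlier work falls into three groups.

- **Special classes.** The answer is yes for systems with one input [CLM89], a case going back to Hilbert and Cartan [H12, C14]. It is also yes for driftless systems with two inputs [MR94]. Avanessoff and Pomet [AP07] obtained partial results for control-affine systems with four states and two inputs.
- **Necessary conditions.** The ruled manifold criterion [S93, R94] proves that many systems are not flat. Linearizable systems satisfy it as well, so it cannot separate the two notions.
- **Differential algebra.** Here the question is a Lüroth problem. By the theorem of Ritt and Kolchin [R50, K73], every differential field between $k$ and $k\langle\eta\rangle$ is generated by one element. Ritt [R50, Appendix] asked for an extension to two differential indeterminates, which would be an analogue of Castelnuovo's theorem on surfaces.

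An affirmative answer in general was asserted in [Ch04] (see Section 2.4). To our knowledge, no counterexample was known.

We answer the question negatively for every number of inputs $m\geqslant2$ (Theorem 2.7). By the single-input result, this range of $m$ is optimal. We also answer Ritt's question negatively, over every ordinary differential field of characteristic zero (Theorem 2.8).

Our approach can be phrased in terms of the theory of structural identifiability of Hong, Ovchinnikov, Pogudin, and Yap [HOPY20]. They show that a hidden quantity can be recovered from observed functions exactly when it lies in the differential field generated by them. They test this through Jacobians of finite prolongations. In this language, a system is flat if it has a parametrization whose arbitrary functions are identifiable from the trajectory.

To disprove flatness, it is thus enough to find a quantity that is identifiable from the arbitrary functions of *every* parametrization but is not identifiable from the trajectory. Our quantity is a solution of a Riccati equation. We read it off the highest nonzero column of the Jacobian of the parametrization, so the argument does not depend on the order of the parametrization. Differentiating with respect to the highest derivative is Hilbert's device [H12], also used in [S93, R94]. The new step is to compare the next-to-highest terms in two equations.

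Section 2 contains the definitions, the model, and the main results. Section 3 constructs the linearizing compensator. Section 4 proves the identifiability obstruction and deduces that the model is not flat. Section 5 treats Ritt's question.

## 2. Linearization Problem

### 2.1. Conventions

(a) Outside of Theorem 2.8 and Section 5, functions are real and $C^\infty$.

(b) A function on a jet space depends on finitely many coordinates. Open sets are nonempty and are defined by conditions on finitely many coordinates.

(c) Vector fields are viewed as derivations and act on vectors componentwise. We say that $X$ *kills* $g$ if $Xg=0$.

### 2.2. Definitions of Linearizability and Flatness

A *model* is a system $\dot{\boldsymbol x}=\boldsymbol f(\boldsymbol x,\boldsymbol u)$ with states $\boldsymbol x\in\mathbb R^n$ and inputs $\boldsymbol u\in\mathbb R^m$. Its *jet space* has coordinates $t,\boldsymbol x,\boldsymbol u,\boldsymbol u^{(1)},\dots$ and carries the derivation
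$$D=\frac{\partial}{\partial t}+\sum_i f_i\frac{\partial}{\partial x_i}+\sum_{i,j}u_i^{(j+1)}\frac{\partial}{\partial u_i^{(j)}}.$$

**Definition 2.1 (Linearizability).** Let $(\hat{\boldsymbol x},\hat{\boldsymbol u})$ be an equilibrium. A *compensator* is a system
$$\dot{\boldsymbol\omega}=\boldsymbol\alpha(\boldsymbol x,\boldsymbol\omega,\boldsymbol\nu),\qquad \boldsymbol u=\boldsymbol\beta(\boldsymbol x,\boldsymbol\omega,\boldsymbol\nu),\qquad \boldsymbol\nu\in\mathbb R^m,$$
defined near a point $(\hat{\boldsymbol x},\hat{\boldsymbol\omega},0)$ at which $\boldsymbol\alpha=0$ and $\boldsymbol\beta=\hat{\boldsymbol u}$.

The compensator is *regular* if it loses no trajectories. That is, every trajectory of the model whose jet at $t_0$ is close enough to that of the equilibrium is, near $t_0$, the projection of a trajectory of the closed-loop system.

The model is *linearizable* at $(\hat{\boldsymbol x},\hat{\boldsymbol u})$ if, for some regular compensator, a local diffeomorphism of the $(\boldsymbol x,\boldsymbol\omega)$-space turns the closed-loop system into a controllable linear system.

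**Definition 2.2 (Flatness).** A model is *flat with a change of time* on an open subset $U$ of its jet space if there are functions $\tau,\eta_1,\dots,\eta_m$ on $U$ and an integer $\rho\geqslant0$ such that

(a) $D\tau$ vanishes nowhere;

(b) $t,\boldsymbol x,\boldsymbol u$ are smooth functions of $\tau,\boldsymbol\eta^{[0]},\dots,\boldsymbol\eta^{[\rho]}$, where $\boldsymbol\eta^{[j]}:=\big(\tfrac1{D\tau}D\big)^j\boldsymbol\eta$.

The model is *flat* on $U$ if one can take $\tau=t$. Then $\boldsymbol\eta$ is called a *flat output*.

**Definition 2.3 (Parametrization).** Consider the jet space of any finite number of arbitrary functions. It has coordinates $\tau,\boldsymbol\eta^{[0]},\boldsymbol\eta^{[1]},\dots$ and total derivative
$$\delta=\frac{\partial}{\partial\tau}+\sum_{i,j}\eta_i^{[j+1]}\frac{\partial}{\partial\eta_i^{[j]}}.$$
A *parametrization* of a model consists of an open set $\Omega$ of jets of order $\rho+1$ and functions $T,\boldsymbol x,\boldsymbol u$ of order at most $\rho$ on $\Omega$. We require that $\delta T$ vanish nowhere and that
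$$D\boldsymbol x=\boldsymbol f(\boldsymbol x,\boldsymbol u),\qquad\text{where } D:=\tfrac1{\delta T}\,\delta .$$
Here $T$ plays the role of $t$, which is why we use the letter $D$ again.

### 2.3. Problem statement and main results

**Problem 2.4.** Is every linearizable model flat on some open set?

**Notation 2.5.** Let $\Sigma_2$ be the model with the nine states $w,a_2,b_2,a_3,b_3,a_4,b_4,z_3,z_4$ and the two inputs $(u_1,u_2)=(a_5,b_5)$ given by
$$
\begin{cases}
\dot w=b_2w,\\
\dot a_j=a_{j+1}-a_2b_j, & j=2,3,4,\\
\dot b_j=b_{j+1}-a_j-b_2b_j, & j=2,3,4,\\
\dot z_j=w\,(a_jb_{j+1}-a_{j+1}b_j)-j\,z_j, & j=3,4.
\end{cases}\tag{1}
$$
It has the equilibrium
$$w=1,\quad (a_2,b_2)=(a_4,b_4)=(1,0),\quad (a_3,b_3)=(a_5,b_5)=(0,1),\quad z_3=-\tfrac13,\quad z_4=\tfrac14.\tag{2}$$
For $m>2$, let $\Sigma_m$ be $\Sigma_2$ together with the integrators $\dot x_{7+i}=u_i$, $3\leqslant i\leqslant m$. We extend (2) by zeros. We will also use the Riccati equation
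$$\dot s=s^2+b_2s-a_2.\tag{3}$$

**Remark 2.6.** The model has a geometric origin. Let $\boldsymbol y(t)$ be a plane curve with $w:=\det(\boldsymbol y,\dot{\boldsymbol y})\neq0$, and write $\boldsymbol y^{(j)}=a_j\boldsymbol y+b_j\dot{\boldsymbol y}$. Then the first three lines of (1) hold, and the last one reads
$$\dot z_j+jz_j=\det\big(\boldsymbol y^{(j)},\boldsymbol y^{(j+1)}\big).$$
The variables of (1) determine the curve only up to $\mathrm{SL}_2$. Equation (3) says that the direction of $s\boldsymbol y+\dot{\boldsymbol y}$ is constant. Choosing a constant direction in the plane makes the model flat. We will see that every parametrization makes such a choice, while the trajectory does not determine one.

**Theorem 2.7.** *For every $m\geqslant2$:*

*(a) the model $\Sigma_m$ is linearizable at the equilibrium (2), by a rational compensator that is affine in $\boldsymbol\nu$;*

*(b) the model $\Sigma_m$ is not flat on any open set, even with a change of time.*

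**Theorem 2.8.** *Let $k$ be an ordinary differential field of characteristic zero, and let $\eta_1,\eta_2$ be differential indeterminates. There is a differential field $L$ with $k\subset L\subset k\langle\eta_1,\eta_2\rangle$ such that*

*(a) $k\langle\eta_1,\eta_2\rangle=L(s)$ for an element $s$ transcendental over $L$;*

*(b) for all $d\geqslant0$ and differential indeterminates $y_1,\dots,y_d$ over $L$, the algebraic closure of $L\langle y_1,\dots,y_d\rangle$ is not algebraic over any purely differentially transcendental extension of $k$.*

*In particular, $L$ is not purely differentially transcendental over $k$.*

### 2.4. Subtleties with other approaches

By Theorem 2.7(a), the model $\Sigma_m$ has a parametrization. So it passes every test for flatness that uses only the existence of a parametrization, including the ruled manifold criterion. Its linear approximation at (2) is controllable as well.

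The known counterexamples to the classical Lüroth problem, such as [AM72], do not suffice either. A unirational field becomes rational after a finite extension, and flatness is insensitive to finite extensions.

Theorem 2.7 is incompatible with the assertion in [Ch04] that dynamically linearizable systems are flat, if these terms are understood as above. We have not tried to locate the source of the discrepancy. The proofs below are self-contained.

## 3. Linearizing Compensator

In this section, we show that $\Sigma_2$ becomes flat once the state $s$ with equation (3) is added, and we deduce Theorem 2.7(a).

**Notation 3.1.** Put $a_1:=0$ and $b_1:=1$. The equations for $\dot a_j$ and $\dot b_j$ in (1) then hold for $j=1$ too. For $1\leqslant j\leqslant5$, put
$$q_j:=a_j-sb_j,\qquad p_j:=wb_j .$$
Where $w\ne0$, this change of variables is invertible:
$$s=-q_1,\qquad w=p_1,\qquad b_j=p_j/p_1,\qquad a_j=q_j-q_1b_j.$$
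It turns (1) and (3) into
$$
\begin{cases}
\dot q_j=q_{j+1}-q_1q_j,& 1\leqslant j\leqslant4,\\
\dot p_j=p_{j+1}+q_1p_j-q_jp_1,& 1\leqslant j\leqslant4,\\
\dot z_j=q_jp_{j+1}-q_{j+1}p_j-jz_j,& j=3,4.
\end{cases}\tag{4}
$$
Indeed,
$$\dot q_j=a_{j+1}-a_2b_j-(s^2+b_2s-a_2)b_j-s(b_{j+1}-a_j-b_2b_j)=q_{j+1}+sq_j,$$
and $\dot p_j=p_{j+1}-wa_j$ with $wa_j=q_jp_1-q_1p_j$. The last line of (4) is immediate.

For $j\geqslant5$, define $q_{j+1}:=\dot q_j+q_1q_j$. By induction,
$$q_1^{(j)}=q_{j+1}+R_j(q_1,\dots,q_j)\tag{5}$$
for some polynomials $R_j$. We extend the equilibrium (2) by $s=-1$. At this point, all $q_j$ equal $1$.

The last two lines of (4) are linear in $\boldsymbol\zeta:=(p_1,p_2,p_3,p_4,z_3,z_4)^{\mathsf T}$ and $p_5$. We write them as
$$\dot{\boldsymbol\zeta}=A\boldsymbol\zeta+Bp_5,$$
where the entries of $A$ and $B$ lie in $\mathbb Z[q_1,\dots,q_5]$.

The next proposition is an instance of the classical canonical form for time-varying linear systems with one input [Si66].

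**Proposition 3.2.** *There are row vectors $\boldsymbol c_0,\dots,\boldsymbol c_6$ over $\mathbb Q(q_1,q_2,\dots)$, defined at the equilibrium, such that $\boldsymbol c_0,\dots,\boldsymbol c_5$ are linearly independent there and $h:=\boldsymbol c_0\boldsymbol\zeta$ satisfies*
$$h^{(i)}=\boldsymbol c_i\boldsymbol\zeta\quad(0\leqslant i\leqslant5),\qquad h^{(6)}=\boldsymbol c_6\boldsymbol\zeta+p_5 .$$

*Proof.* Put $B_0:=B$, $B_{i+1}:=AB_i-\dot B_i$, and $K:=(B_0,\dots,B_5)$. At the equilibrium, all $\dot q_j$ vanish. So $B_i$ takes the value $\hat A^i\hat B$ there, where $\hat A,\hat B$ are the values of $A,B$.

**Claim:** *$K$ is invertible at the equilibrium.* Let $\lambda$ be an indeterminate, and put
$$p_j(\lambda):=\sum_{i=0}^{j-1}(\lambda-1)^i,\qquad z_j(\lambda):=\frac{(\lambda-1)^j}{\lambda+j}.$$
Then $\lambda p_j=p_{j+1}+p_j-p_1$ and $\lambda z_j=p_{j+1}-p_j-jz_j$. Hence the corresponding vector $\boldsymbol\zeta(\lambda)$ satisfies
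$$(\lambda-\hat A)\boldsymbol\zeta(\lambda)=\hat B\,p_5(\lambda).$$
Suppose that a constant row $\boldsymbol c$ annihilates $\hat A^i\hat B$ for $0\leqslant i\leqslant5$. By the Cayley–Hamilton theorem, it annihilates $(\lambda-\hat A)^{-1}\hat B$, so $\boldsymbol c\,\boldsymbol\zeta(\lambda)=0$. The entries of $\boldsymbol\zeta(\lambda)$ are linearly independent: four are polynomials of degrees $0,1,2,3$, and the other two have poles at $-3$ and at $-4$, respectively. Thus $\boldsymbol c=0$, which proves the claim.

Let $\boldsymbol c_0$ be the last row of $K^{-1}$, and put $\boldsymbol c_{i+1}:=\dot{\boldsymbol c}_i+\boldsymbol c_iA$. Then
$$\tfrac{d}{dt}(\boldsymbol c_iB_j)=\boldsymbol c_{i+1}B_j-\boldsymbol c_iB_{j+1}.$$
By induction on $i$, we get $\boldsymbol c_iB_j=0$ for $i+j<5$ and $\boldsymbol c_iB_j=1$ for $i+j=5$. This gives the linear independence. The formulas for $h^{(i)}$ follow from
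$$\tfrac{d}{dt}(\boldsymbol c_i\boldsymbol\zeta)=\boldsymbol c_{i+1}\boldsymbol\zeta+(\boldsymbol c_iB)\,p_5.\qquad\square$$

*Proof of Theorem 2.7(a).* For the added integrators, take $u_i=\nu_i$. It remains to treat $m=2$.

Choose $N\geqslant5$ such that $\boldsymbol c_0,\dots,\boldsymbol c_6$ involve only $q_1,\dots,q_N$. The compensator has the states $s,q_5,\dots,q_N$. We regard $q_1,\dots,q_4$ and $\boldsymbol\zeta$ as functions of $(\boldsymbol x,s)$. The state $s$ obeys (3), and the remaining equations are
$$\dot q_j=q_{j+1}-q_1q_j\quad(5\leqslant j\leqslant N),\qquad\text{where } q_{N+1}:=\nu_1-R_N(q_1,\dots,q_N),$$
$$b_5=\frac{\nu_2-\boldsymbol c_6\boldsymbol\zeta}{w},\qquad a_5=q_5+sb_5 .$$
By (5) and Proposition 3.2, the functions
$$q_1,\ \dot q_1,\ \dots,\ q_1^{(N-1)},\qquad h,\ \dot h,\ \dots,\ h^{(5)}$$
are local coordinates on the closed-loop state space at the equilibrium. In these coordinates, the closed-loop system is
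$$q_1^{(N)}=\nu_1,\qquad h^{(6)}=\nu_2 .$$
This system is linear and controllable, and the equilibrium corresponds to $\boldsymbol\nu=0$.

To check regularity, take a trajectory of $\Sigma_2$ whose jet at $t_0$ is close to that of (2). Solve (3) along it with $s(t_0)=-1$. Define the $q_j$ and $h$ as above, and put $\boldsymbol\nu:=(q_1^{(N)},h^{(6)})$. This is a closed-loop trajectory that projects to the given one. $\square$

## 4. Identifiability Obstruction

We now show that a solution of (3) can be computed from the arbitrary functions of any nondegenerate parametrization (Proposition 4.1). No solution can be computed from the variables of the model (Proposition 4.5). Theorem 2.7(b) follows by comparing the two statements.

### 4.1. Identifiability from a Parametrization

**Proposition 4.1.** *Consider a parametrization of $\Sigma_2$ on $\Omega$, with any number of arbitrary functions. Suppose that $w$ vanishes nowhere and that $dw\wedge dT$ is not identically zero. Then there is a function $s$ on an open subset of $\Omega$ such that*
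$$Ds=s^2+b_2s-a_2 .$$

The proof needs some notation and two lemmas. We will shrink $\Omega$ only by requiring functions of order at most $\rho+1$ to be nonzero, so it remains an open set of jets of order $\rho+1$.

**Notation 4.2.**

(a) For column vectors $\boldsymbol g,\boldsymbol g'$ of two functions, put
$$\nabla\boldsymbol g:=D\boldsymbol g+\begin{pmatrix}0&a_2\\1&b_2\end{pmatrix}\boldsymbol g,\qquad \langle\boldsymbol g,\boldsymbol g'\rangle:=w\det(\boldsymbol g,\boldsymbol g').$$
The trace of this matrix is $b_2=Dw/w$, so
$$D\langle\boldsymbol g,\boldsymbol g'\rangle=\langle\nabla\boldsymbol g,\boldsymbol g'\rangle+\langle\boldsymbol g,\nabla\boldsymbol g'\rangle.\tag{6}$$
With $\boldsymbol v_j:=(a_j,b_j)^{\mathsf T}$, the last three lines of (1) become
$$\boldsymbol v_{j+1}=\nabla\boldsymbol v_j\quad(j=2,3,4),\qquad (D+j)z_j=\langle\boldsymbol v_j,\boldsymbol v_{j+1}\rangle\quad(j=3,4).\tag{7}$$

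(b) Put $e:=1/\delta T$, so that $D=e\delta$. For a component $\eta$ of $\boldsymbol\eta$ and $i\geqslant0$, put
$$\partial_i:=\frac{\partial}{\partial\eta^{[i]}},\qquad T_i:=\partial_iT,\qquad X_i:=\partial_i-T_iD .$$
If there is no change of time, then $e=1$ and $X_i=\partial_i$. Every function is killed by $X_i$ for all large $i$. For $i,l\geqslant1$, we have
$$[X_i,D]=eX_{i-1},\qquad [X_i,X_l]=e\,(T_iX_{l-1}-T_lX_{i-1}).\tag{8}$$
Indeed, $[\partial_i,\delta]=\partial_{i-1}$ shows that both identities hold modulo multiples of $D$. Both sides of each identity kill $T$, and $DT=1$, so the identities hold exactly.

(c) Suppose that $X_iw=0$ for all $i$ and all components $\eta$. Then the form $dw-(Dw)\,dT$ vanishes on all the $\partial_i$ and on $\delta$, so it is zero. This contradicts the hypothesis on $dw\wedge dT$. We may therefore fix a component $\eta$ for which some $X_iw$ is not identically zero.

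**Lemma 4.3.** *After shrinking $\Omega$, there is an integer $r\geqslant1$ with the following properties. For $j\geqslant2$, let $\mathcal V_j$ be the module generated, over the ring of functions, by the $X_i$ with $i\geqslant r+j-2$. Then*

*(a) $X_r\boldsymbol v_2$ vanishes nowhere, and $\mathcal V_2$ kills $w$;*

*(b) each $\mathcal V_j$ is closed under commutators;*

*(c) $X\nabla\boldsymbol g=\nabla X\boldsymbol g+[X,D]\boldsymbol g$ for all $X\in\mathcal V_3$ and all $\boldsymbol g$;*

*(d) $\mathcal V_{j+1}$ kills $\boldsymbol v_j$ for $j=2,3,4$.*

*Proof.* Let $\ell$ be the largest index such that $X_\ell w$ is not identically zero. Shrink $\Omega$ so that $X_\ell w$ vanishes nowhere. For $i\geqslant\ell+2$, formula (8) gives
$$0=[X_i,X_{\ell+1}]\,w=e\,T_i\,X_\ell w,$$
so $T_i=0$.

Applying $X_{\ell+1}$ to $Dw=b_2w$ gives $eX_\ell w=w\,X_{\ell+1}b_2$. Hence the largest $r$ such that $X_r\boldsymbol v_2$ is not identically zero satisfies $r\geqslant\ell+1$. Shrinking $\Omega$ once more gives (a).

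If $i>l\geqslant r$, then $T_i=0$, so $[X_i,X_l]=-eT_lX_{i-1}$ with $i-1\geqslant l$. This gives (b).

By the choice of $r$, the module $\mathcal V_3$ kills $a_2$ and $b_2$. This gives (c), and also (d) for $j=2$. By (8), we have $[\mathcal V_{j+1},D]\subset\mathcal V_j$. The remaining cases of (d) follow by induction from (c) and (7). $\square$

We now put
$$Y_4:=X_{r+2},\qquad Y_3:=[Y_4,D]=eX_{r+1},\qquad Y_2:=[Y_3,D]=e^2X_r-(De)X_{r+1}.$$
Each $Y_j$ generates $\mathcal V_j$ modulo $\mathcal V_{j+1}$. By (7) and Lemma 4.3(c),(d),
$$\boldsymbol\xi:=Y_2\boldsymbol v_2=Y_3\boldsymbol v_3=Y_4\boldsymbol v_4,\qquad\quad Y_j\boldsymbol v_{j+1}=\nabla\boldsymbol\xi+Y_{j-1}\boldsymbol v_j\quad(j=3,4).\tag{9}$$
The vector $\boldsymbol\xi=e^2X_r\boldsymbol v_2$ vanishes nowhere. Each of the equations for $z_3$ and $z_4$ imposes one condition on it.

**Lemma 4.4.** *For $j=3,4$,*
$$\langle\boldsymbol\xi,\nabla\boldsymbol\xi\rangle+2\langle\boldsymbol\xi,Y_{j-1}\boldsymbol v_j\rangle=0 .$$

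*Proof.* For a vector field $X$, put
$$\vartheta(X):=Xz_j-\langle\boldsymbol v_j,X\boldsymbol v_j\rangle.$$
This expression is linear in $X$ over the ring of functions.

Let $X\in\mathcal V_3$, and apply it to the second equation in (7). By Lemma 4.3(a),(c),
$$(D+j)Xz_j+[X,D]z_j=\langle X\boldsymbol v_j,\boldsymbol v_{j+1}\rangle+\big\langle\boldsymbol v_j,\ \nabla X\boldsymbol v_j+[X,D]\boldsymbol v_j\big\rangle .$$
Substituting $Xz_j=\vartheta(X)+\langle\boldsymbol v_j,X\boldsymbol v_j\rangle$ and using (6), we obtain
$$\vartheta([X,D])=2\langle X\boldsymbol v_j,\boldsymbol v_{j+1}\rangle-j\langle\boldsymbol v_j,X\boldsymbol v_j\rangle-(D+j)\,\vartheta(X).\tag{10}$$

For $i\geqslant r+j-1$, we have $X_i\boldsymbol v_j=0$, so (10) reads
$$e\,\vartheta(X_{i-1})=-(D+j)\,\vartheta(X_i).$$
Since $\vartheta(X_i)=0$ for large $i$, descending induction shows that $\vartheta$ vanishes on $\mathcal V_j$. Now (10) with $X=Y_j$ gives
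$$\vartheta(Y_{j-1})=2\langle\boldsymbol\xi,\boldsymbol v_{j+1}\rangle-j\langle\boldsymbol v_j,\boldsymbol\xi\rangle.\tag{11}$$

By Lemma 4.3(b), there is a function $\kappa$ such that $[Y_j,Y_{j-1}]\equiv\kappa Y_{j-1}$ modulo $\mathcal V_j$. The module $\mathcal V_j$ kills $\boldsymbol v_{j-1}$, and $\vartheta$ vanishes on it. Therefore
$$Y_j\boldsymbol\xi=Y_jY_{j-1}\boldsymbol v_{j-1}=[Y_j,Y_{j-1}]\boldsymbol v_{j-1}=\kappa\boldsymbol\xi,\qquad \vartheta([Y_j,Y_{j-1}])=\kappa\,\vartheta(Y_{j-1}).$$
Apply $Y_j$ to (11). Using (9) and $\langle\boldsymbol\xi,\boldsymbol\xi\rangle=0$, we get
$$Y_j\vartheta(Y_{j-1})=\kappa\,\vartheta(Y_{j-1})+2\langle\boldsymbol\xi,\ \nabla\boldsymbol\xi+Y_{j-1}\boldsymbol v_j\rangle .$$
Since $\vartheta(Y_j)=0$, it follows that
$$Y_j\vartheta(Y_{j-1})-Y_{j-1}\vartheta(Y_j)-\vartheta([Y_j,Y_{j-1}])=2\langle\boldsymbol\xi,\ \nabla\boldsymbol\xi+Y_{j-1}\boldsymbol v_j\rangle.\tag{12}$$

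We can also expand the left-hand side of (12) from the definition of $\vartheta$. Both $Y_j$ and $Y_{j-1}$ kill $w$, and the second derivatives cancel. What remains is
$$-2\langle Y_j\boldsymbol v_j,Y_{j-1}\boldsymbol v_j\rangle=-2\langle\boldsymbol\xi,Y_{j-1}\boldsymbol v_j\rangle.$$
Comparing this with the right-hand side of (12) proves the lemma. $\square$

*Proof of Proposition 4.1.* By (9), we have $Y_3\boldsymbol v_4=\nabla\boldsymbol\xi+Y_2\boldsymbol v_3$. The two cases of Lemma 4.4 therefore read
$$\langle\boldsymbol\xi,\nabla\boldsymbol\xi\rangle+2\langle\boldsymbol\xi,Y_2\boldsymbol v_3\rangle=0,\qquad 3\langle\boldsymbol\xi,\nabla\boldsymbol\xi\rangle+2\langle\boldsymbol\xi,Y_2\boldsymbol v_3\rangle=0 .$$
Hence $\langle\boldsymbol\xi,\nabla\boldsymbol\xi\rangle=0$. For $\boldsymbol\xi=(\xi_1,\xi_2)^{\mathsf T}$, this means
$$\xi_2D\xi_1-\xi_1D\xi_2=\xi_1^2+b_2\xi_1\xi_2-a_2\xi_2^2.\tag{13}$$
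If $\xi_2$ were identically zero, then (13) would give $\xi_1=0$, which is impossible. So we may shrink $\Omega$ to the set where $X_rb_2\neq0$. Dividing (13) by $\xi_2^2$ shows that
$$s:=\frac{\xi_1}{\xi_2}=\frac{X_ra_2}{X_rb_2}$$
is the required function. $\square$

### 4.2. Non-identifiability from the Model

**Proposition 4.5.** *Let $m\geqslant2$. No function $s$ on an open subset of the jet space of $\Sigma_m$ satisfies $Ds=s^2+b_2s-a_2$.*

*Proof.* Assume that such an $s$ exists, and shrink its domain so that $w$ vanishes nowhere. Let $\mathcal A$ be the module of vector fields that kill $s$. It is closed under commutators.Applying $X\in\mathcal A$ to the equation for $s$ gives
$$[X,D]\,s=s\,Xb_2-Xa_2.\tag{14}$$
In particular, if $X\in\mathcal A$ kills $a_2$ and $b_2$, then $[X,D]\in\mathcal A$. We use this repeatedly, writing $\partial_g$ for the partial derivative with respect to a coordinate $g$.

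(i) For large $l$, we have $\partial_{u_i^{(l)}}\in\mathcal A$. Since $[\partial_{u_i^{(l+1)}},D]=\partial_{u_i^{(l)}}$, descending induction gives $\partial_{a_5},\partial_{b_5}\in\mathcal A$.

(ii) The commutators of $\partial_{a_5}$ and $\partial_{b_5}$ with $D$ are
$$\partial_{a_4}-wb_4\partial_{z_4}\quad\text{and}\quad\partial_{b_4}+wa_4\partial_{z_4}.$$
The commutator of these two fields is $2w\,\partial_{z_4}$. Hence $\partial_{z_4},\partial_{a_4},\partial_{b_4}\in\mathcal A$.

(iii) Modulo the fields already found, the commutators of $\partial_{a_4}$ and $\partial_{b_4}$ with $D$ are
$$\partial_{a_3}-wb_3\partial_{z_3}\quad\text{and}\quad\partial_{b_3}+wa_3\partial_{z_3}.$$
As in (ii), we obtain $\partial_{z_3},\partial_{a_3},\partial_{b_3}\in\mathcal A$.

(iv) Modulo the fields already found, the commutators of $\partial_{a_3}$ and $\partial_{b_3}$ with $D$ are $\partial_{a_2}$ and $\partial_{b_2}$. So these lie in $\mathcal A$ as well.

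It follows that
$$[\partial_{a_2},D]=-\partial_{b_2}-b_2\partial_{a_2}-b_3\partial_{a_3}-b_4\partial_{a_4}\in\mathcal A.$$
Thus (14) with $X=\partial_{a_2}$ reads $0=-1$, a contradiction. $\square$

### 4.3. Non-flatness

It remains to check that a flat output gives a parametrization. This is well known. We derive it from the termination principle behind [HOPY20, Lemma 3.18]: once a derivative of an output fails to increase the rank of the Jacobian, so do all its higher derivatives.

**Lemma 4.6.** *In the setting of Definition 2.2, the map $\Phi:=(\tau,\boldsymbol\eta^{[0]},\dots,\boldsymbol\eta^{[\rho+1]})$ is a submersion on some open subset of $U$.*

*Proof.* List $d\tau$ first, and then the forms $d\eta_i^{[j]}$, ordered by $j$ and then by $i$. Take the longest initial segment with $j\leqslant\rho+1$ that is linearly independent at some point of $U$, and hence on an open set.

Suppose that the lemma fails. Then, on that open set, the next form $d\eta_i^{[j]}$ is a linear combination of its predecessors with smooth coefficients. The Lie derivative along $\frac1{D\tau}D$ kills $d\tau$ and raises the order of each other form by one. So every $d\eta_i^{[l]}$ with $l\geqslant j$ is a combination of its predecessors too. Hence the rank of $(\tau,\boldsymbol\eta^{[0]},\dots,\boldsymbol\eta^{[\rho+l]})$ is at most $(m-1)l+C$, with $C$ independent of $l$.

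On the other hand, the $m(l+1)$ coordinates $\boldsymbol u,\dots,\boldsymbol u^{(l)}$ are smooth functions of this tuple. For large $l$, this is a contradiction. $\square$

*Proof of Theorem 2.7(b).* Suppose that $\Sigma_m$ is flat with a change of time on $U$. After shrinking $U$, we may assume that $w$ vanishes nowhere and, by Lemma 4.6, that $\Phi$ is a submersion. Then $\Omega:=\Phi(U)$ is open.

By assumption, $t,\boldsymbol x,\boldsymbol u$ are the pullbacks of functions $T,\boldsymbol x,\boldsymbol u$ of order at most $\rho$ on $\Omega$. Applying $D$ to $t=T\circ\Phi$ gives
$$1=D\tau\cdot(\delta T\circ\Phi).$$
So $\delta T$ vanishes nowhere, and substitution of the $\boldsymbol\eta^{[j]}$ carries the derivation $\frac1{\delta T}\delta$ to $D$. Therefore these functions satisfy (1) on $\Omega$ and give a parametrization of $\Sigma_2$.

The form $dw\wedge dT$ pulls back to $dw\wedge dt\ne0$, so Proposition 4.1 applies. It gives a solution $s$ of the Riccati equation on an open subset of $\Omega$. Then $s\circ\Phi$ is a solution on an open subset of $U$, which contradicts Proposition 4.5. $\square$

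## 5. Differential Lüroth Problem

The computations in Section 4 use only commutation relations between derivations, so they also apply to differential fields.

*Proof of Theorem 2.8.* Let $L:=k(\boldsymbol x,\boldsymbol u,\boldsymbol u^{(1)},\dots)$ be the field of rational functions in the variables of $\Sigma_2$. Extend the derivation $D$ of $k$ to $L$ by (1). Adjoin an indeterminate $s$, and extend $D$ to $L(s)$ by (3). Both fields have differential transcendence degree $2$ over $k$.

By Notation 3.1, formula (5), and Proposition 3.2, we have $L(s)=k\langle q_1,h\rangle$. Hence $\eta_1:=q_1$ and $\eta_2:=h$ are differential indeterminates over $k$. This proves (a).

To prove (b), note that $L\langle y_1,\dots,y_d\rangle$ is the field of rational functions in the variables of $\Sigma_{d+2}$. Let $E$ be its algebraic closure. Derivations extend uniquely to algebraic extensions, so identities between them persist in $E$.

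The proof of Proposition 4.5 applies with "function" meaning an element of $E$ and with the $k$-linear partial derivatives in the variables of $\Sigma_{d+2}$. It shows that the Riccati equation (3) has no solution in $E$.

Now suppose that $E$ is algebraic over $k\langle\tilde{\boldsymbol\eta}\rangle$ for a family $\tilde{\boldsymbol\eta}$ of differential indeterminates. For a component $\eta$ of $\tilde{\boldsymbol\eta}$, let $X_i$ be the extension of $\partial/\partial\eta^{(i)}$ to $E$. Each element of $E$ is killed by $X_i$ for all large $i$, and (8) holds with $e=1$ and all $T_i=0$. Since $w$ is transcendental over $k$, we can choose $\eta$ so that $X_iw\neq0$ for some $i$.

Together with (1), these are the only facts used in Lemmas 4.3 and 4.4 and in the proof of Proposition 4.1. The shrinking steps are not needed, because nonzero elements of $E$ are invertible. We conclude that $X_ra_2/X_rb_2\in E$ solves (3), a contradiction. $\square$
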